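\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharpness for the disordered Ising model]{Sharpness of the phase transition for the Ising model with quenched disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

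\begin{abstract}
We prove that the ferromagnetic Ising model with i.i.d.\ couplings has a sharp phase transition. At every temperature above the onset of spontaneous magnetisation the averaged susceptibility is finite, and correlations decay exponentially, both on average and almost surely. The law of the couplings is arbitrary, and the graph may be any transitive graph. In particular the result covers the whole Griffiths phase of the dilute Ising model on $\Z^d$, $d\ge2$. The proof rests on a weakened differential inequality, as does that of Muirhead for strongly correlated Gaussian percolation, and also gives a lower bound on the magnetisation near criticality.
\end{abstract}

\keywords{Ising model, quenched disorder, sharp phase transition, random currents}
\maketitle

\section{Introduction}

A ferromagnet has a \textit{sharp phase transition} if its correlations decay exponentially at all temperatures above the one at which it becomes magnetised. This rules out an intermediate phase with zero magnetisation and infinite susceptibility.

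\smallskip
For the Ising model with translation-invariant couplings, sharpness is a theorem of Aizenman, Barsky and Fern\'andez \cite{abf87}. As in Menshikov's work on percolation \cite{men86}, the proof rests on a differential inequality. For the magnetisation $M(\beta,h)$ it has the form
\begin{equation}
\label{e:abf}
M\le h\,\partial_hM+M^3+CM^2\,\partial_\beta M ,
\end{equation}
and its force comes from the small factor in front of $\partial_\beta M$. Other proofs, and extensions to other homogeneous spin systems, can be found in \cite{dct16,dcrt19,pv26}.

\smallskip
Much less is understood when the couplings are random. Rare regions of strong couplings produce singularities above the critical temperature \cite{gri69}, and exponential decay has been established only in part of the high-temperature phase, by comparison or expansion methods \cite{opr83,dkp95}. Analogues of \eqref{e:abf} hold for each realisation of the couplings, but the factor $M^2$ becomes a \textit{local} magnetisation near the edge whose coupling is being varied. This factor is small on average. However, it is strongly correlated with the influence of that edge, so the inequality cannot simply be averaged. One has to exclude the possibility that long-range correlations are carried by a sparse, well-magnetised network which is determined by the disorder alone.

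\smallskip
Muirhead \cite{mui22} met a similar obstruction, a layer of randomness that the classical arguments cannot control, in strongly correlated Gaussian percolation. His idea was to cut the randomness in two at an adjustable scale. The part above the scale is treated all at once, by a Russo-type inequality which shows that a small shift of the parameter outweighs it. The part below is controlled by the smallness of the connection probability. Balancing the two gives a Menshikov-type inequality that is weaker than the classical one, but still implies sharpness.

\smallskip
We follow him in settling for a weaker inequality. Our argument for quenched disorder also involves a cut, according to the influence of a coupling rather than its spatial scale. For the averaged magnetisation we obtain, for every small $\eps>0$,
\begin{equation}
\label{e:new}
(1-\eta)M\le h\,\partial_hM+\eta\,\beta\,\partial_\beta M,\qquad
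\eta=\exp\Big(8-c\,\eps^2\,\big|\log M(\beta+\eps,h)\big|^{1/8}\Big).
\end{equation}
The factor $\eta$ is larger than any power of $M$, and is evaluated at a shifted temperature. Nevertheless \eqref{e:new} is enough to prove sharpness.

\subsection{Main result}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph with a root $o$, and let $B_R$ be the ball of radius $R$ around $o$. Let $(J_e)$ be i.i.d.\ random variables in $[0,\infty)$ indexed by the edges, with $\P[J_e>0]>0$. For a finite set of vertices $\Lambda$, $\beta>0$ and $h\ge0$, let $\av{\cdot}_{\Lambda,\beta,h}$ be the expectation under the measure on $\{\pm1\}^\Lambda$ with weights
\[ \exp\Big(\beta\sum_{xy\subset\Lambda}J_{xy}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big). \]
We omit $h$ when it is zero, and a superscript $+$ indicates plus boundary conditions. Define
\[ \theta_R(\beta)=\E\av{\sigma_o}^+_{B_R,\beta},\qquad \theta(\beta)=\lim_{R\to\infty}\theta_R(\beta),\qquad \chi(\beta)=\sup_{\Lambda\ni o}\sum_{x\in\Lambda}\E\av{\sigma_o\sigma_x}_{\Lambda,\beta}, \]
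and let $\beta_c=\inf\{\beta:\theta(\beta)>0\}$. One always has $\beta_c>0$ (see Section \ref{s:boot}). On $\Z^d$, $\beta_c$ is finite exactly when $\P[J_e>0]$ exceeds the bond percolation threshold \cite{accn87}.

\begin{theorem}[Sharpness]
\label{t:main}
For every such graph and every such law of the couplings:
\begin{enumerate}
\item If $\beta<\beta_c$, then $\chi(\beta)<\infty$, and there is a $c>0$ such that
\[ \theta_R(\beta)\le e^{-cR},\qquad R\ge1. \]
\item If $\beta_c<\beta_0<\infty$, then there is a $C>0$ such that
\[ \theta(\beta)\ge\exp\big(-C(\beta-\beta_c)^{-32}\big),\qquad\beta\in(\beta_c,\beta_0]. \]
\end{enumerate}
\end{theorem}

\noindent The averaged and the almost sure notions of a high-temperature phase therefore agree.

\begin{corollary}[Equality of critical points]
\label{c:main}
We have $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$. Moreover, for $\beta<\beta_c$ there is a $c>0$ such that, almost surely, for every vertex $x$ there is a $C_x(J)<\infty$ with
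\[ \av{\sigma_x\sigma_y}^+_{G,\beta}\le C_x(J)\,e^{-c\,d(x,y)}\qquad\text{for all }y. \]
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{t:main} and Proposition \ref{p:boot} below. For the second, take $x=o$. By Griffiths' inequality, $\av{\sigma_o\sigma_y}^+_{G,\beta}\le\av{\sigma_o}^+_{B_R,\beta}$ whenever $y\notin B_R$. For small $c>0$ the sum $\sum_Re^{cR}\av{\sigma_o}^+_{B_R,\beta}$ has finite mean, so it is almost surely finite.
\end{proof}

We add some comments.
\begin{enumerate}
\item The basic example is the dilute model on $\Z^d$, in which $J_e$ is $1$ with probability $p$ and $0$ otherwise. Here Theorem \ref{t:main} applies throughout the Griffiths phase, which lies between the critical points of the pure and the dilute model. To our knowledge, sharpness was not known for this model, or for any other non-degenerate law on $\Z^d$ with $d\ge3$ and $\beta_c<\infty$.

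\item We make no assumption on the moments of $J_e$, and none on the amenability or unimodularity of $G$.

\item The proof gives a universal bound on energy fluctuations. In \textit{any} ferromagnetic Ising model, the energy of $k$ edges with bounded couplings has variance $O(k^{15/8})$; see Proposition \ref{p:energy}. We have not tried to optimise this exponent or the exponent $32$.
\end{enumerate}

\subsection{Overview of the proof}
The role played in \cite{mui22} by the OSSS inequality is played here by a random current inequality, which is essentially that of \cite{abf87,dct16}. Let $m$ be the magnetisation of $o$ for fixed couplings. Schematically,
\begin{equation}
\label{e:scheme}
m\le m^2+h\,\partial_hm+\sum wf^2\qquad\text{and}\qquad\beta\,\partial_\beta m=\sum wf .
\end{equation}
Both sums run over a cluster $U\ni o$ and a vertex $y$ adjacent to it. The quantity $f$ is the magnetisation of $y$ once $U$ has been deleted, and $w$ is a weight. We observe that $w$ is a \textit{decreasing} function of the couplings outside $U$. So it suffices to show that $\E[wf^2]$ is much smaller than $\E[wf]$ for every decreasing $w$, given only that $f$ is small on average.

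\smallskip
For this we tilt the disorder by $wf^2$, and ask how the tilt could make $f$ large. Since $w$ is decreasing, it can only push a coupling upwards through the influence of that coupling on $f$. We split the couplings at influence $\eps$.
\begin{itemize}
\item The couplings of influence below $\eps$ may be arbitrarily numerous. A Russo-type inequality (Proposition \ref{p:russo}) shows that their combined effect is outweighed by raising $\beta$ by order $\eps$.
\item The number of couplings of influence above $\eps$ is at most of order $(\eps^{-2}|\log f|)^8$ (Proposition \ref{p:count}).
\end{itemize}
Hence, if $f$ were not small under the tilt, it would not be small on average at $\beta+\eps$. This gives \eqref{e:new}, which we then iterate with $\eps$ a negative power of $|\log M|$.

\smallskip
The first step compares the couplings one at a time, in the spirit of martingale proofs of transport inequalities \cite{mar96} and of Vanneuville's coupling approach to sharpness \cite{van22}. The second uses the familiar $\ell^2$ bound on pivotal probabilities in a product measure, a relative of the estimate behind \cite{ccfs89}.

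\subsection{Open questions}
We expect a power law in the second item of Theorem \ref{t:main}, and our method does not give one. We also do not treat disordered Potts and random-cluster models. Random currents are not available for them, and Proposition \ref{p:energy} has no analogue at a first-order transition.

\subsection{Organisation of the paper}
Section \ref{s:cluster} derives \eqref{e:scheme}. Section \ref{s:sharp} proves Theorem \ref{t:main}, apart from the bound on the number of influential edges, which is the subject of Section \ref{s:energy}. The appendix states the classical results that we use.

\subsection{Notation}
For an edge $e=xy$ we write $\sigma_e=\sigma_x\sigma_y$, and $\av{X;Y}$ denotes a covariance. We abbreviate $\{a\}\triangle\{x\}$ by $ax$ when it denotes a set of sources. The symbols $\P$ and $\E$ always refer to the disorder.

\section{Cluster decompositions of the Ising model}
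\label{s:cluster}

In this section $(V,E)$ is a finite graph with deterministic couplings $K_e\ge0$ and no external field. For $S\subset V$, let $\av{\cdot}_S$ be the model on the subgraph induced by $S$, and let
\[ Z_S=2^{-|S|}\sum_{\sigma\in\{\pm1\}^S}\exp\Big(\sum_{e\subset S}K_e\sigma_e\Big),\qquad\av{\cdot}=\av{\cdot}_V. \]
This includes the model of the introduction. Take $V=\Lambda\cup\{\g\}$, where the \textit{ghost} $\g$ is joined to each vertex of $\Lambda$ by an edge of coupling $h$, and set $K_e=\beta J_e$ on the other edges. Then $\av{\sigma_x}_{\Lambda,\beta,h}=\av{\sigma_x\sigma_\g}$.

\smallskip
Throughout the section we fix distinct vertices $a,b\in V$.

\subsection{Dependence on one coupling}

\begin{lemma}
\label{l:one}
Fix all couplings except $K_e$, and let $f(K)$ be the value of $\av{\sigma_a\sigma_b}$ when $K_e=K$. There is a $\Delta\in[0,1]$ such that, for $K'\le K$,
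\begin{equation}
\label{e:one}
\tfrac14\Delta\,(\tanh K-\tanh K')\le f(K)-f(K')\le\Delta\,(\tanh K-\tanh K').
\end{equation}
In particular,
\begin{equation}
\label{e:one2}
f(K)-f(0)\le4\cosh^2(K)\,Kf'(K)\qquad\text{and}\qquad Kf'(K)\le4f(K).
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\tanh K$, $t'=\tanh K'$, and let $\av{\cdot}_0$ be the model with $K_e=0$. Since $e^{K\sigma_e}$ is proportional to $1+t\sigma_e$,
\[ f(K)-f(K')=\frac{(t-t')\,\av{\sigma_a\sigma_b;\sigma_e}_0}{(1+t\av{\sigma_e}_0)(1+t'\av{\sigma_e}_0)}. \]
By Griffiths' inequalities this gives \eqref{e:one} with $\Delta=\av{\sigma_a\sigma_b;\sigma_e}_0$. Hence $f'(K)\cosh^2K\in[\Delta/4,\Delta]$ and $f(K)\ge\Delta t/4$, and \eqref{e:one2} follows.
\end{proof}

\subsection{Random currents}
A \textit{current} is a function $\n:E\to\{0,1,\dots\}$. Its weight is $\rho(\n)=\prod_eK_e^{\n_e}/\n_e!$, and its set of \textit{sources} $\partial\n$ consists of the vertices at which the total current is odd. For a pair of currents $(\n_1,\n_2)$, call an edge \textit{open} if $\n_1+\n_2$ is positive on it, and write $x\lr y$ if $x$ and $y$ are joined by open edges. For a set $\mathcal E$ of pairs and $A\subset V$, put
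\[ \W^A[\mathcal E]=Z_V^{-2}\sum_{\partial\n_1=A,\ \partial\n_2=\emptyset}\rho(\n_1)\rho(\n_2)\,\id_{\mathcal E}. \]
The total mass of $\W^A$ is $\av{\sigma_A}$. So $\W=\W^\emptyset$ is a probability measure, and we use the same symbol for its expectation. Let $\calS$ be the set of vertices \textit{not} connected to $b$.

\smallskip
Let $U\subset V$ contain $a$ and $x$. Let $Q_U(x)$ be the sum of $\rho(\n_1)\rho(\n_2)$ over pairs of currents on the edges inside $U$ such that $\partial\n_1=ax$, $\partial\n_2=\emptyset$, and all of $U$ is connected. Set $w_U=(Z_{V\setminus U}/Z_V)^2$, and define
\begin{equation}
\label{e:T}
T_j(x,y)=\sum_{U:\ a,x\in U,\ b,y\notin U}Q_U(x)\,w_U\,\av{\sigma_b\sigma_y}_{V\setminus U}^{\,j},\qquad j=0,1,2.
\end{equation}

\begin{lemma}
\label{l:T}
For all $x,y\in V$:
\begin{enumerate}
\item $\av{\sigma_a\sigma_b;\sigma_x\sigma_y}=T_1(x,y)+T_1(y,x)$.
\item $T_2(x,y)=\W\big[\id_{\{a,x\in\calS,\ y\notin\calS\}}\av{\sigma_a\sigma_x}_\calS\big]$.
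\item $T_1(x,y)^4\le\W[a\lr x,\ b\lr y,\ a\nlr b]$.
\item $w_U$ lies in $(0,1]$, and is non-increasing in the coupling of each edge inside $V\setminus U$.
\end{enumerate}
\end{lemma}

\begin{proof}
When the cluster of a vertex is prescribed, the edges leaving it carry no current. The sum over currents then factorises over the cluster and its complement. We use this repeatedly.

\smallskip
(1) By the switching lemma, the covariance equals $\W^{ab\triangle xy}[a\nlr b]$. By parity, on this event the cluster $U$ of $a$ contains exactly one of $x$ and $y$. If it contains $x$, the currents inside $U$ contribute $Q_U(x)$, and those outside contribute $Z_{V\setminus U}^2\av{\sigma_b\sigma_y}_{V\setminus U}$.

\smallskip
(2) We compute $\W^{ax}[a\nlr b,\ b\lr y]$ in two ways. Decomposing over the cluster of $a$, and using \eqref{e:square} in $V\setminus U$, gives $T_2(x,y)$. Decomposing over the cluster of $b$ gives the right-hand side.

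\smallskip
(3) We have $T_0(x,y)\le\W^{ax}[a\nlr b]\le1$, so $T_1^2\le T_0T_2\le T_2$ by the Cauchy--Schwarz inequality. By (2) and Jensen's inequality,
\[ T_2(x,y)^2\le\W\big[\id_{\{a,x\in\calS,\ y\notin\calS\}}\av{\sigma_a\sigma_x}_\calS^2\big]. \]
Given $\calS$, the currents inside $\calS$ are sourceless and otherwise unconstrained. So by \eqref{e:square} the right-hand side is the probability in (3).

\smallskip
(4) Clearly $Z_{V\setminus U}\le Z_V$. For $e\subset V\setminus U$, Griffiths' inequality gives $\partial_{K_e}\log w_U=2(\av{\sigma_e}_{V\setminus U}-\av{\sigma_e}_V)\le0$.
\end{proof}

\subsection{An inequality for fixed couplings}

\begin{lemma}
\label{l:quenched}
Let $m=\av{\sigma_a\sigma_b}$. Then, summing over ordered pairs of adjacent vertices,
\[ m\le m^2+\sum_{(x,y)}K_{xy}\,T_2(x,y). \]
\end{lemma}

\begin{proof}
Let $S\subset V$ contain $a$ but not $b$. By Griffiths' inequality, $m$ is at most the expectation of $\sigma_a$ when all spins outside $S$ are set to $+1$. That is the magnetisation of $a$ in the model on $S$ with fields $H_x=\sum_{y\notin S}K_{xy}$. By the GHS inequality it is at most its linearisation at zero field, so
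\[ m\le\sum_{x\in S,\ y\notin S}K_{xy}\av{\sigma_a\sigma_x}_S . \]
Use this bound with $S=\calS$ when $a\in\calS$, and use $m\le1$ otherwise. Now average over $\W$, and apply Lemma \ref{l:T}(2) together with $\W[a\notin\calS]=m^2$.
\end{proof}

\section{Sharpness of the phase transition}
\label{s:sharp}

We return to random couplings. Fix $0<j_0\le j_1<\infty$ with $\P[j_0\le J_e\le j_1]>0$, and a compact interval $I\subset(0,\infty)$. Unless stated otherwise, the constants $c,C>0$ depend only on $I$ and the law of $J_e$. Define
\[ M_\Lambda(\beta,h)=\E\av{\sigma_o}_{\Lambda,\beta,h}\qquad\text{and}\qquad M(\beta,h)=\sup_{\Lambda\ni o}M_\Lambda(\beta,h). \]
By Griffiths' inequality both are non-decreasing in $\beta$ and $h$, and $M(\beta,h)\le\E\av{\sigma_o}^+_{B_R,\beta,h}$ for every $R$. Hence
\begin{equation}
\label{e:hto0}
\lim_{h\downarrow0}M(\beta,h)\le\theta(\beta).
\end{equation}
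Lemma \ref{l:one} justifies differentiating $M_\Lambda$ under the expectation.

\subsection{Preliminaries: the Russo-type inequality and influential edges}
\label{s:prelim}
Fix a finite set $\Lambda$, a vertex $y\in\Lambda$, $h>0$, and $\eps\in(0,1]$ with $\beta,\beta+\eps\in I$. Let
\[ f=\av{\sigma_y}_{\Lambda,\beta,h}\in[\tanh h,1]. \]
The \textit{influence} of an edge $e\subset\Lambda$ is $u_e=K_e\,\partial_{K_e}\log f$, where $K_e=\beta J_e$. By \eqref{e:one2} it lies in $[0,4]$. Let
\[ N_\kappa=\#\{e\subset\Lambda:\ J_e\le j_1,\ u_e\ge\kappa\}. \]
Finally, let $w$ be any measurable function of $(J_e)_{e\subset\Lambda}$ with values in $(0,1]$ that is non-increasing in each coordinate. Let $\nu$ be the law of the couplings tilted by $wf^2$, so that $\E_\nu[X]=\E[wf^2X]/\E[wf^2]$.

\smallskip
The next two results treat the two sides of the cut. They are proved in Sections \ref{s:russo} and \ref{s:energy} respectively.

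\begin{proposition}[Russo-type inequality]
\label{p:russo}
There are $c\in(0,1]$ and $C>0$ such that
\[ -\log\E\av{\sigma_y}_{\Lambda,\beta+\eps,h}\le\E_\nu[-\log f]+C\,\E_\nu[N_{c\eps}]. \]
\end{proposition}

\begin{proposition}[Few influential edges]
\label{p:count}
For every $\kappa\in(0,1]$ and every realisation of the couplings,
\[ N_\kappa\le C\kappa^{-16}|\log f|^8 . \]
\end{proposition}

\noindent We use them in the following form.

\begin{corollary}
\label{c:ratio}
If $M(\beta+\eps,h)\le e^{-n}$, then
\[ \E[wf^2]\le\eta(\eps,n)\,\E[wf],\qquad\text{where}\quad\eta(\eps,n)=\exp\big(8-c\,\eps^2n^{1/8}\big). \]
\end{corollary}

\begin{proof}
Put $r=\E[wf]/\E[wf^2]=\E_\nu[1/f]$. By transitivity, $\E\av{\sigma_y}_{\Lambda,\beta+\eps,h}\le e^{-n}$. The two propositions therefore give
\[ n\le C\eps^{-16}\,\E_\nu\big[(8+\log(1/f))^8\big]\le C\eps^{-16}(8+\log r)^8 , \]
where the last step uses the concavity of $t\mapsto(8+\log t)^8$ on $[1,\infty)$.
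\end{proof}

\subsection{The Menshikov-type differential inequality}

\begin{proposition}
\label{p:mens}
Let $\eps\in(0,1]$, $\beta,\beta+\eps\in I$ and $h>0$. Suppose that $M(\beta+\eps,h)\le e^{-n}$, and let $\eta=\eta(\eps,n)$. Then for every finite $\Lambda\ni o$,
\begin{equation}
\label{e:mens}
(1-\eta)M_\Lambda(\beta,h)\le h\,\partial_hM_\Lambda(\beta,h)+\eta\,\beta\,\partial_\beta M_\Lambda(\beta,h).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:quenched} with $V=\Lambda\cup\{\g\}$, $a=o$ and $b=\g$, so that $m=\av{\sigma_o}_{\Lambda,\beta,h}$. By \eqref{e:T}, $T_j(\g,y)=0$ and $T_2(x,\g)=T_1(x,\g)$. So by Lemma \ref{l:T}(1), the edges to the ghost contribute exactly $h\,\partial_hm$. With the sums now restricted to adjacent $x,y\in\Lambda$, we obtain
\begin{equation}
\label{e:two}
m\le m^2+h\,\partial_hm+\sum_{(x,y)}K_{xy}T_2(x,y)\qquad\text{and}\qquad\beta\,\partial_\beta m=\sum_{(x,y)}K_{xy}T_1(x,y).
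\end{equation}

Fix $(x,y)$ and a set $U$ in the sum \eqref{e:T}, and condition on the couplings of all edges that meet $U$. This determines $K_{xy}Q_U(x)$. The couplings inside $\Lambda\setminus U$ are still i.i.d., and by Lemma \ref{l:T}(4) the weight $w_U$ is non-increasing in them. Also $\av{\sigma_\g\sigma_y}_{V\setminus U}=\av{\sigma_y}_{\Lambda\setminus U,\beta,h}$. So Corollary \ref{c:ratio} applies in $\Lambda\setminus U$ with $w=w_U$. Averaging and summing over $U$ gives
\[ \E[K_{xy}T_2(x,y)]\le\eta\,\E[K_{xy}T_1(x,y)]. \]
The same corollary with $w=1$ gives $\E[m^2]\le\eta\,\E[m]$. Taking expectations in \eqref{e:two} proves \eqref{e:mens}.
\end{proof}

\subsection{Analysis of the differential inequality}

\begin{proposition}
\label{p:finite}
For every compact interval $I_0\subset(0,\infty)$ there are $C,n_*>0$ such that, for $\beta\in I_0$ and $n\ge n_*$,
\[ \theta(\beta)<e^{-n}\quad\Longrightarrow\quad\chi\big(\beta-Cn^{-1/32}\big)<\infty . \]
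\end{proposition}

\begin{proof}
Take $I=[\tfrac12\min I_0,\max I_0]$. By \eqref{e:hto0} there is an $h_0>0$ with $M(\beta,h_0)\le e^{-n}$. For $k\ge0$ set
\[ n_k=2^kn,\qquad\eps_k=n_k^{-1/32},\qquad\eta_k=\eta(\eps_k,n_k)=\exp\big(8-c\,n_k^{1/16}\big),\qquad s_k=\frac{n_k}{1-\eta_k}. \]
Starting from $\beta_0=\beta$, define
\[ \beta_{k+1}=(\beta_k-\eps_k)e^{-\eta_ks_k}\qquad\text{and}\qquad h_{k+1}=h_ke^{-s_k}. \]
If $n_*$ is large, then $\eta_k\le1/2$ for all $k$, and $\sum_k\eta_kn_k\le n^{-1/32}$. Hence all $\beta_k$ lie in $I$, and they decrease to a limit $\beta_\infty\ge\beta-Cn^{-1/32}$.

\smallskip
We claim that $M(\beta_k,h_k)\le e^{-n_k}$ for all $k$. Assume this for some $k$, and consider the curve
\[ \beta(s)=(\beta_k-\eps_k)e^{-\eta_ks},\qquad h(s)=h_ke^{-s},\qquad0\le s\le s_k. \]
By monotonicity $M(\beta(s)+\eps_k,h(s))\le e^{-n_k}$. So Proposition \ref{p:mens} applies along the curve, and gives
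\[ \frac{d}{ds}M_\Lambda(\beta(s),h(s))\le-(1-\eta_k)M_\Lambda(\beta(s),h(s)). \]
Therefore $M_\Lambda(\beta_{k+1},h_{k+1})\le e^{-n_k}M_\Lambda(\beta_k,h_k)\le e^{-n_{k+1}}$ for every $\Lambda$, which proves the claim.

\smallskip
Finally, $\log(h_0/h_k)=\sum_{i<k}s_i\le n_k-n+2\sum_i\eta_in_i\le n_k$. Thus $M_\Lambda(\beta_\infty,h_k)\le h_k/h_0$ for all $k$ and $\Lambda$. Dividing by $h_k$ and letting $k\to\infty$ gives
\[ \sum_{x\in\Lambda}\E\av{\sigma_o\sigma_x}_{\Lambda,\beta_\infty}=\partial_hM_\Lambda(\beta_\infty,0)\le1/h_0 . \]
Since $\chi$ is non-decreasing, the result follows.
\end{proof}

\subsection{Bootstrapping to exponential decay}
\label{s:boot}
In the homogeneous model one would now apply the Simon--Lieb inequality \cite{sim80,lie80}. Its two factors are positively correlated functions of the disorder, so it cannot be averaged as it stands. We return instead to the backbone expansion \cite{aiz82,af86}, in which the corresponding factors are negatively correlated.

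\begin{proposition}
\label{p:boot}
For $L\ge0$, let
\[ \varphi_L=\E[\tanh\beta J_e]\sum_{x\in B_L,\ y\notin B_L,\ y\sim x}\E\av{\sigma_o\sigma_x}_{B_L,\beta}. \]
Then $\theta_R(\beta)\le\varphi_L\,\theta_{R-L-1}(\beta)$ for all $R>L$. Consequently, if $\chi(\beta)<\infty$, then there is a $c=c(\beta,G)>0$ such that $\theta_R(\beta)\le e^{-cR}$ for all $R\ge1$.
\end{proposition}

Taking $L=0$ and $\beta$ small shows that $\beta_c>0$.

\begin{proof}
Identify all vertices outside $B_R$ to a single vertex $z$, and let $E$ be the set of edges meeting $B_R$. Then $\av{\sigma_o}^+_{B_R,\beta}=\av{\sigma_o\sigma_z}_E$, where in this proof a subscript indicates the set of edges present. For $F\subset E$, let $t^F=\prod_{e\in F}\tanh\beta J_e$, and let $\partial F$ be the set of vertices of odd degree in $F$. For $E'\subset E$, the high-temperature expansion reads
\[ \av{\sigma_v\sigma_{v'}}_{E'}=\frac1{Y(E')}\sum_{F\subset E',\ \partial F=vv'}t^F,\qquad Y(E')=\sum_{F\subset E',\ \partial F=\emptyset}t^F . \]

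Fix an ordering of $E$. Given $F$ with $\partial F=oz$, walk from $o$ as follows. At the current vertex, inspect the incident edges not yet inspected, in order, until an edge of $F$ is found, and cross that edge. Stop on leaving $B_L$. By parity the walk cannot get stuck before then. Let $\gamma$ be the resulting path and $y(\gamma)\in B_{L+1}$ its endpoint. The set $\bar\gamma$ of inspected edges is determined by $\gamma$, and $F$ produces $\gamma$ if and only if $F\cap\bar\gamma=\gamma$. Hence
\[ \av{\sigma_o\sigma_z}_E=\sum_\gamma q(\gamma)\,\av{\sigma_{y(\gamma)}\sigma_z}_{E\setminus\bar\gamma},\qquad q(\gamma)=t^\gamma\,\frac{Y(E\setminus\bar\gamma)}{Y(E)} . \]
As in Lemma \ref{l:T}(4), $q(\gamma)$ is non-increasing in the couplings outside $\bar\gamma$. The other factor is non-decreasing in these couplings and does not depend on the rest. Its mean is at most $\theta_{R-L-1}(\beta)$, by Griffiths' inequality and transitivity. Conditioning on the couplings in $\bar\gamma$ and applying Harris' inequality gives
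\[ \theta_R(\beta)\le\theta_{R-L-1}(\beta)\sum_\gamma\E[q(\gamma)]. \]

Let $E_L$ be the set of edges inside $B_L$. Setting the couplings outside $E_L\cup\bar\gamma$ to zero, and using $Y(E_L\cup\bar\gamma)\ge Y(E_L)$, we get $q(\gamma)\le t^\gamma\,Y(E_L\setminus\bar\gamma)/Y(E_L)$. Now fix the last edge $xy$ of $\gamma$. For $F'\subset E_L\setminus\bar\gamma$ with $\partial F'=\emptyset$, the set $(\gamma\setminus\{xy\})\cup F'\subset E_L$ has sources $ox$. It determines $(\gamma,F')$, since $\gamma$ is recovered by adding the edge $xy$ and running the walk. So the paths with last edge $xy$ have total weight at most $\tanh(\beta J_{xy})\av{\sigma_o\sigma_x}_{B_L,\beta}$. Thus $\sum_\gamma\E[q(\gamma)]\le\varphi_L$, which is the first claim.

\smallskip
Finally, $\sum_L\varphi_L\le\deg(G)\,\chi(\beta)$. If this is finite then $\varphi_L<1$ for some $L$. Iterating the first claim, and using $\theta_R(\beta)\le\theta_0(\beta)<1$ for small $R$, gives exponential decay.
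\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\beta<\beta'<\beta_c$. Then $\theta(\beta')=0$, so Proposition \ref{p:finite} applies at $\beta'$ with $n$ as large as we like. Hence $\chi(\beta)<\infty$, and Proposition \ref{p:boot} completes the proof of the first item.

\smallskip
For the second item, take $I_0=[\beta_c,\beta_0]$ and $n=\max\{n_*,(2C/(\beta-\beta_c))^{32}\}$ in Proposition \ref{p:finite}. If $\theta(\beta)<e^{-n}$, then $\chi$ is finite at a point larger than $\beta_c$. By Proposition \ref{p:boot}, $\theta$ vanishes at that point, which is impossible. So $\theta(\beta)\ge e^{-n}$.
\end{proof}

\subsection{Proof of the Russo-type inequality}
\label{s:russo}

\begin{proof}[Proof of Proposition \ref{p:russo}]
Label the edges inside $\Lambda$ by $1,\dots,N$, and let $\F_i=\sigma(J_1,\dots,J_i)$. Let $f^{(i)}$ be the magnetisation of $y$ when the $k$-th coupling is $\beta J_k$ for $k\le i$ and $(\beta+\eps)J_k$ for $k>i$. Put $f_i=\E[f^{(i)}\mid\F_i]$, which lies in $[\tanh h,1]$. Then $f_0=\E\av{\sigma_y}_{\Lambda,\beta+\eps,h}$ and $f_N=f$. With $v_i=u_i\id_{\{J_i\le j_1\}}$, we will show that
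\begin{equation}
\label{e:step}
\E_\nu\big[\log(f_i/f_{i-1})\,\big|\,\F_{i-1}\big]\le C\,\nu\big[v_i\ge c\eps\,\big|\,\F_{i-1}\big].
\end{equation}
Averaging under $\nu$ and summing over $i$ then gives the proposition. From now on we fix $i$ and condition on $\F_{i-1}$. Let $J$ and $J'$ be independent copies of $J_i$.

\smallskip
\noindent\textit{Step 1: The gain from shifting $\beta$.}
Replace the $i$-th coupling in $f^{(i)}$ by $K$, average over $J_{i+1},\dots,J_N$ under $\P$, divide by $f_{i-1}$, and call the result $\psi(K)$. Then
\[ f_i/f_{i-1}=\psi(\beta J_i)\qquad\text{and}\qquad\E[\psi((\beta+\eps)J)]=1 . \]
By averaging, $\psi$ satisfies \eqref{e:one} with some number $\lambda\ge0$ in place of $\Delta$. Since $\psi(0)\ge0$, we have $\lambda\le4/\E[\tanh((\beta+\eps)J)]\le C$. Also $\tanh((\beta+\eps)J)-\tanh(\beta J)\ge c\eps$ when $J\in[j_0,j_1]$. Therefore
\begin{equation}
\label{e:gain}
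\E[\psi(\beta J)]\le1-c_1\lambda\eps .
\end{equation}

\smallskip
\noindent\textit{Step 2: The effect of the tilt.}
Write $w(s)$, $f(s)$ and $v_i(s)$ for the values of $w$, $f$ and $v_i$ when $J_i=s$, and let $F(s)=w(s)f(s)^2$. Under $\nu$, the conditional law of $J_i$ has density $\phi(s)=\E[F(s)]/\E[F(J)]$ with respect to the law of $J$. Here the expectations include the variables $J_{i+1},\dots,J_N$. Since $\psi$ is non-decreasing with oscillation at most $\lambda$,
\begin{align}
\E_\nu[\psi(\beta J_i)\mid\F_{i-1}]-\E[\psi(\beta J)]
&=\E\big[(\phi(J)-\phi(J'))(\psi(\beta J)-\psi(\beta J'))\id_{\{J'<J\}}\big]\nonumber\\
&\le\lambda\,\frac{\E\big[(F(J)-F(J'))_+\id_{\{J'<J\}}\big]}{\E[F(J)]}.\label{e:cov}
\end{align}
Now freeze all couplings except $J_i$. For $s'<s$ we have $w(s')\ge w(s)$, and so
\[ F(s)-F(s')\le w(s)\big(f(s)^2-f(s')^2\big)\le2D(s),\qquad D(s):=w(s)f(s)\big(f(s)-f(0)\big). \]
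If $s\le j_1$, then $D(s)\le CF(s)v_i(s)$ by \eqref{e:one2}. If $s>j_1$, take any $s''\in[j_0,j_1]$. By \eqref{e:one} we have $f(s)-f(0)\le C(f(s'')-f(0))$, and hence also $f(s)\le Cf(s'')$. Since $w(s)\le w(s'')$, this gives $D(s)\le CD(s'')$. Averaging over $s''$ and combining the two cases,
\[ \E[D(J)]\le C\,\E[F(J)v_i(J)]. \]
So the right-hand side of \eqref{e:cov} is at most $C_1\lambda\,\E_\nu[v_i\mid\F_{i-1}]$.

\smallskip
\noindent\textit{Step 3: Comparison.}
Using $\log x\le x-1$, \eqref{e:gain}, Step 2 and $v_i\le4$,
\[ \E_\nu\big[\log(f_i/f_{i-1})\,\big|\,\F_{i-1}\big]\le\lambda\,\E_\nu[C_1v_i-c_1\eps\mid\F_{i-1}]\le4C_1\lambda\,\nu[v_i\ge c_1\eps/C_1\mid\F_{i-1}]. \]
As $\lambda\le C$, this proves \eqref{e:step}.
\end{proof}

\section{Energy fluctuations and influential edges}
\label{s:energy}

It remains to prove Proposition \ref{p:count}, which is a deterministic statement. We work again in the setting of Section \ref{s:cluster}.

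\subsection{A universal variance bound}

\begin{proposition}
\label{p:energy}
For every $B>0$ there is a $C_B>0$ with the following property. In any finite ferromagnetic Ising model, if $D$ is a set of $k$ edges whose couplings are at most $B$, then
\[ \var\Big(\sum_{e\in D}K_e\sigma_e\Big)\le C_B\,k^{15/8}. \]
\end{proposition}

\begin{proof}
Fix distinct vertices $a,b$. Let $\pi_e$ be the $\W$-probability that $a\nlr b$ and that opening $e$ would connect $a$ to $b$. By items (1) and (3) of Lemma \ref{l:T},
\begin{equation}
\label{e:covpiv}
\av{\sigma_a\sigma_b;\sigma_e}\le2\pi_e^{1/4}.
\end{equation}

Condition on the parities of $\n_1$ and $\n_2$ on every edge. An edge on which one of them is odd is open. The remaining edges are open independently, with probabilities $p_e=1-\cosh^{-2}K_e$. Let $\iota_e$ be the conditional probability that such an edge is pivotal for $\{a\lr b\}$. Bessel's inequality for the indicator of this increasing event gives $\sum_ep_e(1-p_e)\iota_e^2\le1/4$. The conditional probability of the event defining $\pi_e$ is $(1-p_e)\iota_e$ for these edges, and zero for the others. Since $p_e/(1-p_e)=\sinh^2K_e\ge K_e^2$, Jensen's inequality yields
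\[ \sum_eK_e^2\,\pi_e^2\le1/4 . \]
Together with \eqref{e:covpiv}, this gives $\sum_{e\in D}\big(K_e\av{\sigma_a\sigma_b;\sigma_e}\big)^8\le64B^6$. By H\"older's inequality,
\[ \sum_{e\in D}K_e\av{\sigma_a\sigma_b;\sigma_e}\le(64B^6)^{1/8}\,k^{7/8}. \]
Now let $ab$ range over $D$, multiply by $K_{ab}\le B$, and sum.
\end{proof}

\subsection{Counting influential edges}

\begin{proof}[Proof of Proposition \ref{p:count}]
Let $D$ be the set of edges counted by $N_\kappa$, and suppose that $k=|D|\ge1$. For $s\in[0,1]$, multiply the couplings in $D$ by $e^s$. Let $Z(s)$ be the resulting partition function on $\Lambda\cup\{\g\}$, and let $f_s$ be the resulting magnetisation of $y$. The couplings in $D$ remain below $e\,j_1\max I$. So Proposition \ref{p:energy}, applied to the modified model, gives
\[ \frac{d^2}{ds^2}\log Z(s)=\sum_{e\in D}e^sK_e\av{\sigma_e}+\var\Big(\sum_{e\in D}e^sK_e\sigma_e\Big)\le C_2k^{15/8} \]
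for some $C_2\ge1$. On the other hand, $Z(s)f_s$ is the total weight of the currents with sources $\{y,\g\}$. This is a sum of exponentials in $s$ with non-negative coefficients, so it is log-convex. Hence $\frac{d^2}{ds^2}\log f_s\ge-C_2k^{15/8}$. The derivative of $\log f_s$ at $s=0$ is $\sum_{e\in D}u_e\ge\kappa k$. Therefore
\[ 0\ge\log f_s\ge\log f+s\kappa k-\tfrac12C_2s^2k^{15/8}. \]
The choice $s=\kappa k^{-7/8}/C_2\le1$ gives $\kappa^2k^{1/8}\le2C_2|\log f|$, as required.
\end{proof}

\appendix
\section{Classical results}

The first three statements concern a finite graph with non-negative couplings, and $\sigma_A=\prod_{x\in A}\sigma_x$.

\subsection{Griffiths' inequalities \cite{ks68}}
For all sets of vertices $A$ and $A'$, we have $\av{\sigma_A}\ge0$ and $\av{\sigma_A;\sigma_{A'}}\ge0$. In particular $\av{\sigma_A}$ is non-decreasing in every coupling.

\subsection{The GHS inequality \cite{ghs70}}
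For external fields $(\lambda H_x)$ with $H_x\ge0$, the magnetisation of any vertex is a concave function of $\lambda\ge0$.

\subsection{Random currents and the switching lemma \cite{ghs70,aiz82}}
We have $Z_V\av{\sigma_A}=\sum_{\partial\n=A}\rho(\n)$. For all vertices $a,b$,
\[ \av{\sigma_A}\av{\sigma_a\sigma_b}=\W^{A\triangle ab}[a\lr b]. \]
The case $A=ab$ is
\begin{equation}
\label{e:square}
\av{\sigma_a\sigma_b}^2=\W[a\lr b].
\end{equation}

\subsection{Harris' inequality \cite{har60}}
If $X$ is a bounded non-decreasing function and $X'$ a bounded non-increasing function of finitely many independent real random variables, then $\E[XX']\le\E[X]\,\E[X']$.

\end{document}
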